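\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\str}{{\rm str}}
\newcommand{\rf}{\mathsf{r}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{quest}[theo]{Question}
\newtheorem{rem}[theo]{Remark}

\title{Slice surfaces and quantum invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

In 2009 M.~Eisermann \cite{Ei} found a relation between the Jones polynomial and 4-dimensional topology: if a link in $S^3$ bounds a \emph{ribbon} surface $S$, its Kauffman bracket has a zero of order at least $\chi(S)$ at $q=A^2=i$. For ribbon links he also proved a congruence modulo $32$. A.~Carrega and B.~Martelli \cite{CM} extended the first result to colored trivalent graphs $G$ in $\#_g(S^1\times S^2)$. Their inequality
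$$
\ord_i\langle G\rangle\geq \chi(S)-\frac r2
$$
is the main theorem of Chapter 5 of Carrega's thesis \cite{Ca}. Here $S$ is a ribbon surface bounded by the odd sub-link of $G$, and $r$ is the number of red vertices.

A slice link violating one of these results would contradict the slice-ribbon conjecture for links, and \cite[Section 5.1]{Ca} asks whether there is a slice link, or a graph with slice odd sub-link, that violates the inequality. In this paper we prove that there is none. More precisely:
\begin{itemize}
\item the inequality holds for every locally flat surface without closed components, in every topological 4-manifold with the homology of a handlebody (Theorem~\ref{theorem:main});
\item Eisermann's divisibility and congruence both hold for every link with vanishing Milnor invariants, for instance for topologically slice links and boundary links (Theorem~\ref{theorem:Milnor});
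\item the divisibility does not follow from the Alexander module having maximal rank (Proposition~\ref{prop:Bing}).
\end{itemize}

As far as we know, the divisibility was open even for smoothly slice links with three components. With two components it follows from the Alexander polynomial \cite[Chapter 3]{Ca}. Suzuki \cite{Su} gave another proof for ribbon links, and Habiro announced the divisibility for boundary links in \cite[Remark 8.11]{Ha}. Du Preez, Silva, Yu and Gong \cite{DSYG} conjectured that part of Eisermann's condition follows from the maximal rank of the Alexander module, and checked it for several families of links.

The proofs use the fact that the values $t=1$ and $t=-1$ of the variable of the Jones polynomial are 2-adically close, as in Habiro's work \cite{Ha}. We borrow several other ideas. Alternating sums over sets of crossing changes come from Goussarov \cite{Go}; for finite type invariants of ribbon knots see Ng \cite{Ng}. The presentation of the group of a surface follows Milnor \cite{Mi} and Stallings \cite{St}, and the transversality argument follows Orr \cite{Orr}. The fermionic form of the Temperley-Lieb algebra is classical \cite{PS}. The reflections we use belong to the supergroup $OSp(1|2)$, whose role at $q=i$ is suggested by the physics literature \cite{CJSSS,MW}. The argument of Subsection~\ref{subsec:div} is modeled on Gabber's involutivity theorem \cite{Ga}.

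\subsection*{Structure of the paper}

$1.$ In the first section we state the results.

$2.$ In the second section we reduce the main theorem to links in $S^3$.

$3.$ The third section contains the topological part of the proof. It includes a short argument that already settles the case of smooth surfaces.

$4.$ The fourth section contains the algebraic part of the proof.

$5.$ The fifth section is about Milnor invariants and the Alexander module.

$6.$ In the last section we ask two questions.

\section{Statement}

\subsection{Preliminaries}

We set $M_g:=\#_g(S^1\times S^2)$, $q:=A^2$ and $\delta:=-q-q^{-1}$, and we write $\Z_2$ for $\Z/2\Z$. We use skein theory as in \cite[Chapter 1]{Ca} and \cite{Li}. In particular a framed trivalent graph $G\subset M_g$ with an admissible coloring has a Kauffman bracket $\langle G\rangle\in\Q(A)$. The empty link has bracket $1$ and the unknot has bracket $\delta$.

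\begin{defn}
The \emph{order} $\ord_if\in\Z\cup\{+\infty\}$ of $f\in\Q(A)$ is the exponent of the irreducible polynomial $A^4+1$ in $f$. Hence $\ord_i\delta=1$.
\end{defn}

The order of a bracket does not depend on the framing. The Jones polynomial $V(L)\in\Z[t^{\pm1/2}]$ of an oriented link in $S^3$ has value $1$ on the unknot and satisfies
\begin{equation}\label{eqn:skein}
t^{-1}V(L_+)-tV(L_-)=(t^{1/2}-t^{-1/2})V(L_0).
\end{equation}
For $L\neq\varnothing$ and $d\geq1$, we have $\ord_i\langle L\rangle\geq d$ if and only if $(t+1)^{d-1}$ divides $V(L)$.

\begin{defn}
The \emph{angles} of a vertex with colors $a,b,c$ are $\frac{a+b-c}2$, $\frac{b+c-a}2$, $\frac{c+a-b}2$. The vertex is \emph{red} if two or three of its angles are odd. The \emph{odd sub-link} of $G$ is the union of the edges with odd color.
\end{defn}

A \emph{surface} in a 4-manifold is compact, properly embedded and, unless we say otherwise, has no closed components. It may be disconnected or non orientable. A smooth surface in $D^4$ is \emph{ribbon} if it can be put in Morse position without maxima.

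\begin{defn}
A \emph{homology handlebody} is a compact oriented topological 4-manifold with boundary $M_g$ and with the integral homology of a bouquet of $g$ circles. For $g=0$ we call it a \emph{homology ball}.
\end{defn}

The standard example is the 4-dimensional handlebody $W_g$ of genus $g$.

\subsection{Main theorems}

\begin{theo}\label{theorem:main}
Let $G\subset M_g$ be a colored framed trivalent graph with $r$ red vertices. If the odd sub-link of $G$ bounds a locally flat surface $S$ in a homology handlebody, then
$$
\ord_i\langle G\rangle\geq\chi(S)-\frac r2 .
$$
\begin{proof}
By Propositions~\ref{prop:handles} and \ref{prop:graphs} it suffices to consider links in $S^3$. For them the inequality follows from the topological Theorem~\ref{theorem:topol} and the algebraic Theorem~\ref{theorem:quantum}.
\end{proof}
\end{theo}

The bound is sharp for every value of $\chi(S)$: for a connected orientable $S$, the link $\partial S\subset\partial(S\times D^2)$ has bracket $\delta^{\chi(S)}$ \cite[Section 1]{CM}, and unlinks give the larger values. The next corollary is immediate. Its first point answers the two questions of \cite{Ca} in the negative.

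\begin{cor}
$\ $
\begin{enumerate}
\item If the odd sub-link of $G\subset M_g$ bounds $k$ disjoint locally flat disks in $W_g$, then $\ord_i\langle G\rangle+\frac r2\geq k$.
\item If the bracket of a knot $K\subset M_g$ has a pole of order $n>0$ at $q=i$, then every connected orientable locally flat surface in $W_g$ bounded by $K$ has genus at least $\frac{n+1}2$.
\end{enumerate}
\end{cor}

For links in $S^3$ we can replace sliceness by a weaker hypothesis. Let $O^n$ be the $n$-component unlink, and set $\widetilde V(L):=V(L)/V(O^n)$ if $L$ has $n$ components. The signed determinant of a knot $K$ is $\det K=V(K)|_{t=-1}$.

\begin{theo}\label{theorem:Milnor}
Let $L=K_1\cup\ldots\cup K_n\subset S^3$ be an oriented link all of whose Milnor invariants vanish. Then
\begin{enumerate}
\item $\ord_i\langle L\rangle=n$, hence $\widetilde V(L)\in\Z[t,t^{-1}]$;
\item $\widetilde V(L)\equiv V(K_1)\cdots V(K_n)$ modulo $(t-1)^4(t^2+1)$, hence
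$$
\widetilde V(L)|_{t=-1}\equiv\det K_1\cdots\det K_n \pmod{32}.
$$
\end{enumerate}
\end{theo}

By Stallings' theorem \cite{St} the hypothesis holds for topologically slice links and for boundary links. These links also have an Alexander module of maximal rank, but that property is not enough:

\begin{prop}\label{prop:Bing}
Let $L$ be the $6$-component link obtained by Bing doubling each component of the Borromean rings. Its Alexander module has the maximal rank $5$, and $\ord_i\langle L\rangle=4$.
\end{prop}

\section{Reduction to links in $S^3$}\label{sec:reduction}

In this section we get rid of the handles and of the vertices. A rational function is \emph{regular} if its order is non negative.

\subsection{Removing the handles}

\begin{prop}\label{prop:handles}
If Theorem~\ref{theorem:main} holds for links in $S^3$, it holds for links in $M_g$.
\begin{proof}
Let $L\subset M_g$ bound $S$ in a homology handlebody $W$. Present $M_g$ as the 0-surgery on an unlink $U_1\cup\ldots\cup U_g\subset S^3$, and put $L$ in the exterior of the unlink. Since $H_1(W,\partial W)=H^3(W)=0$, the map $H_1(M_g)\to H_1(W)$ is onto and hence an isomorphism. So if we attach to $W$ the $g$ 2-handles that undo the surgery, we get a homology ball $Z$ in which the $U_j$'s bound the co-cores.

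Let $L_a\subset S^3$ be the union of $L$ and $a_j$ parallel copies of $U_j$, for $j=1,\ldots,g$. It bounds in $Z$ the union of $S$ and $\sum a_j$ disks. Therefore
\begin{equation}\label{eqn:cables}
\ord_i\big(\delta^{-\sum a_j}\langle L_a\rangle\big)\geq\chi(S).
\end{equation}

The link $L$ is $\Z_2$-homologically trivial, so it crosses the disk spanned by $U_j$ an even number of times. By the fusion rule, $L$ is a finite linear combination of graphs that cross this disk along a single edge of even color $c_j$. In $M_g$ only the terms with all $c_j=0$ survive, and they have the same bracket as in $S^3$. In $S^3$ a copy of $U_j$ multiplies each term by $\lambda_{c_j}$, where $\lambda_c=-q^{c+1}-q^{-c-1}$.

For even $c$ the function $\lambda_c/\delta$ takes the value $(-1)^{c/2}(c+1)$ at $q=i$. These values are distinct. So there is a polynomial $P$ with regular coefficients such that $P(\lambda_0/\delta)=1$ and $P(\lambda_c/\delta)=0$ for the other colors $c$ that occur. If we color every $U_j$ with $P(U_j/\delta)$ and evaluate in $S^3$, we get the bracket of $L\subset M_g$. We conclude by (\ref{eqn:cables}).
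\end{proof}
\end{prop}

\subsection{Removing the vertices}

\begin{prop}\label{prop:graphs}
If Theorem~\ref{theorem:main} holds for links in $M_g$, it holds for graphs.
\begin{proof}
Let $L=\partial S$ be the odd sub-link of $G$. Suppose that $\Sigma\subset M_g$ is an embedded compact surface without closed components that meets $L$ in some arcs of $\partial\Sigma$, the \emph{feet}. Let $L_\Sigma$ be the link obtained from $L\cup\partial\Sigma$ by deleting the interior of the feet, and let $w(\Sigma)$ be $\chi(\Sigma)$ minus the number of feet. By attaching $\Sigma$ to $S$ in a collar we get a surface bounded by $L_\Sigma$. Hence
\begin{equation}\label{eqn:Sigma}
\ord_i\langle L_\Sigma\rangle\geq\chi(S)+w(\Sigma).
\end{equation}

First we replace all the Jones-Wenzl projectors of $G$ by identities. An angle $\alpha$ of a vertex corresponds to $\alpha$ parallel strands. We group consecutive strands in pairs and fill each pair with a band. If $\alpha$ is odd we leave out the strand nearest to the center of the vertex. There are three cases with some strand left out:
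\begin{itemize}
\item one odd angle: the strand is an arc of $L$;
\item two odd angles: the two strands are obtained from an arc of $L$ by attaching the end of a band, which gives a foot;
\item three odd angles: the three strands bound a junction of three bands.
\end{itemize}
Along an edge of color $n$ the bands fill consecutive pairs of strands, and one strand belongs to $L$ if $n$ is odd. A projector absorbs any braid up to a power of $A$. So we may move the strand of $L$ over the bands on both sides of the projector, and suppose that it is the last one. In this way we get a link $L_{\Sigma_0}$. Each red vertex gives a foot or a junction and contributes $-\frac12$ to $w$. Thus $w(\Sigma_0)=-\frac r2$.

Now we put the projectors back. They satisfy
$$
f^{(j+1)}=f^{(j)}-\frac{\Delta_{j-1}}{\Delta_j}\,f^{(j)}e_jf^{(j)},\qquad \Delta_j=(-1)^j\frac{q^{j+1}-q^{-j-1}}{q-q^{-1}},
$$
and $\ord_i\Delta_j$ is $1$ for $j$ odd and $0$ for $j$ even. Hence $f^{(n)}$ is a combination, with regular coefficients, of words in the elements $\delta^{-1}e_j$ ($j$ odd) and $\delta e_j$ ($j$ even). Inserting $e_j$ with $j$ odd cuts a band and increases $w$ by $1$. Inserting $e_j$ with $j$ even joins a band to the next band, or to $L$, and decreases $w$ by $1$. Therefore $\langle G\rangle$ is a combination with regular coefficients of terms $\delta^{w(\Sigma_0)-w(\Sigma)}\langle L_\Sigma\rangle$. By (\ref{eqn:Sigma}) each of them has order at least $\chi(S)-\frac r2$.
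\end{proof}
\end{prop}

\section{The topological part of the proof}

In this section we first show how to remove the maxima of a smooth surface. Then we replace a locally flat surface by a smooth one whose group has a suitable representation.

\subsection{Removing the maxima}\label{subsec:maxima}

\begin{defn}
An \emph{expansion} of a link $L\subset S^3$ is a link obtained by adding the boundaries of $p\geq0$ disjoint disks in $S^3\setminus L$ and then performing $p$ band moves. The bands may cross the disks. The expansion is a \emph{fusion} if every new circle is connected to $L$ through the bands.
\end{defn}

\begin{lem}\label{lem:Morse}
Let $F\subset D^4$ be a smooth surface. There is a ribbon surface $F'$ such that $\chi(F')=\chi(F)$ and $\partial F'$ is a fusion of $\partial F$. Moreover there is an epimorphism $\pi_1(D^4\setminus F')\to\pi_1(D^4\setminus F)$ that sends the set of meridians onto the set of meridians.
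\begin{proof}
Put $F$ in Morse position with the saddles above the minima and below the $p$ maxima. Just below the maxima we see $\partial F$ and $p$ circles bounding disjoint disks in its complement. The saddles are disjoint bands attached to this link. As $F$ has no closed components, we can choose $p$ bands that connect all the circles to $\partial F$. Move them above the other saddles, and let $F'$ be the part of $F$ below them. The exterior of $F$ is obtained from that of $F'$ by adding 2- and 3-handles \cite[Section 6.2]{GS}, and every component of $F$ meets $F'$.
\end{proof}
\end{lem}

\begin{lem}\label{lem:fusion}
Let $L'$ be a fusion of $L$. If every expansion $L''$ of $L'$ has $\ord_i\langle L''\rangle\geq d$, then $\ord_i\langle L\rangle\geq d$.
\begin{proof}
We may suppose that $L\neq\varnothing$ and $d\geq2$. Shrink the disks and the bands that define $L'$ into a thin neighborhood of a graph with some ends on $L$. Fix $k\geq1$. By general position there are $k$ copies of this configuration that lie in disjoint neighborhoods $N_1,\ldots,N_k$ and are each isotopic to the original one by an isotopy preserving $L$.

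For $I\subset\{1,\ldots,k\}$ let $L_I$ be the link obtained from $L$ using the copies with index in $I$, with the orientation induced by one of $L$. Then $L_\varnothing=L$ and each $L_{\{j\}}$ is isotopic to $L'$. If $j\in I$, the link $L_I$ is an expansion of $L_{\{j\}}$, because the disks of the other copies are disjoint from $L_{\{j\}}$. Hence $(t+1)^{d-1}$ divides $V(L_I)$ for every $I\neq\varnothing$.

There is a set of crossing changes inside $N_j$ that pulls the bands of the $j^{\rm th}$ copy off its disks. After these changes the disks and the bands form embedded disks, each attached to $L$ along one arc, and we can retract them inside $N_j$. So $L_I$ is obtained from $L_{\{1,\ldots,k\}}$ by performing the changes in $N_j$ for all $j\notin I$. By (\ref{eqn:skein}) a crossing change satisfies the local relation
$$
V(L_+)-V(L_-)=(t-1)\big((t+1)V(L_-)+t^{1/2}V(L_0)\big).
$$
Telescoping in each of the $k$ neighborhoods we get
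$$
\sum_I(-1)^{|I|}V(L_I)\in(t-1)^k\,\Z[t^{\pm1/2}].
$$
Thus in the ring $\Z[t^{\pm1/2}]/(t+1)^{d-1}$ the class of $V(L)$ is divisible by every power of $t-1$. In this ring $(t-1)^{d-1}=((t+1)-2)^{d-1}$ is a multiple of $2$, so the class is divisible by every power of $2$. The ring is a free abelian group of finite rank, so the class is zero.
\end{proof}
\end{lem}

\begin{rem}
Every expansion of $\partial F'$ bounds a ribbon surface with Euler characteristic $\chi(F)$. So the two lemmas, Eisermann's theorem and Section~\ref{sec:reduction} already prove Theorem~\ref{theorem:main} for smooth surfaces in $W_g$. The same alternating sum shows that a finite type invariant that vanishes on all ribbon links vanishes on all smoothly slice links.
\end{rem}

\subsection{Labelings}

Let $\K:=\Q_2(\zeta)$, where $\Q_2$ is the field of 2-adic numbers and $\zeta$ is a primitive $8^{\rm th}$ root of unity. We set $i:=\zeta^2$. Let $\Lambda_n$ be the Grassmann algebra over $\K$ with $n$ odd generators. All algebra homomorphisms preserve the parity.

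Given a supercommutative ring $C$, let $\cS(C)$ be the set of column vectors $u=(1-\xi\eta,\xi,\eta)^T$ with $\xi,\eta\in C$ odd. We call $\xi$ and $\eta$ the \emph{coordinates} of $u$. We define
$$
u^*:=(1-\xi\eta,-\eta,\xi),\qquad u\cdot v:=u^*v,\qquad \rf_u:=2uu^*-1\in GL_3(C),
$$
and we call $\rf_u$ a \emph{reflection}. The product $u\cdot v$ is even and symmetric, and $u\cdot u=1$. It follows that
\begin{equation}\label{eqn:reflections}
\rf_u^2=1,\qquad \rf_uv=2(u\cdot v)u-v\in\cS(C),\qquad \rf_u\rf_v\rf_u=\rf_{\rf_uv}.
\end{equation}
To see that $w=\rf_uv$ lies in $\cS(C)$ it suffices to consider a Grassmann algebra over $\Q$. There the equation $w\cdot w=1$ determines the first entry of $w$, whose constant term is $1$. The first column of $\rf_u$ contains $2\xi$ and $2\eta$, so over $\K$ the reflection determines $u$.

\begin{defn}
A $\K$-algebra $C$ \emph{has deficiency} $d$ if it is a quotient of some $\Lambda_{2m}$ by an ideal generated by $2(m-d)$ odd elements. (We do not ask $d$ to be maximal.)

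A $C$-\emph{labeling} of a smooth surface $F\subset D^4$ is a homomorphism $\pi_1(D^4\setminus F)\to GL_3(C)$ that sends each meridian to some reflection $\rf_u$. We call $u$ the \emph{label} of the meridian. The labeling is \emph{full} if the coordinates of the labels generate $C$. We use the same words for links in $S^3$.
\end{defn}

\begin{lem}\label{lem:2-adic}
Let $\mathcal F$ be the free pro-$2$ group on $\mu_1,\ldots,\mu_m$. Let $C_0$ be the Grassmann algebra over the $2$-adic integers generated by the coordinates of vectors $u_1,\ldots,u_m$. There is a continuous homomorphism $\mathcal F\to GL_3(C_0)$ sending $\mu_j$ to $\rf_{u_j}$. Every $g$ in the image preserves $\cS(C_0)$ and satisfies $g\rf_ug^{-1}=\rf_{gu}$.
\begin{proof}
Reflections are congruent to $1$ modulo $2$, and the matrices with this property form a pro-$2$ group. The last statement follows from (\ref{eqn:reflections}) by continuity.
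\end{proof}
\end{lem}

\subsection{Locally flat surfaces}

\begin{theo}\label{theorem:topol}
Suppose that $L\subset S^3$ bounds a locally flat surface $S$ in a homology ball $Z$. Then $L$ bounds a smooth surface $F\subset D^4$ with a full $C$-labeling, for some $C$ of deficiency $\chi(S)$.
\end{theo}

The surface $F$ may have a much larger genus than $S$.

\begin{proof}
The surface $S$ has a normal disk bundle $\nu S$ extending a tubular neighborhood of $L$ \cite[Section 9.3]{FQ}. Let $Y$ be the associated circle bundle, $X$ the exterior of $S$, and $\pi:=\pi_1(X)$. For each of the $m$ components of $S$ we choose a meridian $\mu_j$ of $L$, represented by a based loop in $S^3\setminus L$.

Each component of $S$ retracts onto a bouquet of circles, and there are $b=m-\chi(S)$ circles in total. Over the $l^{\rm th}$ circle lies a torus or a Klein bottle $T_l\subset Y$. Its group has two generators $\mu_{j(l)},c_l$ and one relator $c_l\mu_{j(l)}c_l^{-1}\mu_{j(l)}^{\pm1}$. By the Thom isomorphism
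$$
H_k(X;\Z_2)\cong H_{k+1}(Z,X;\Z_2)\cong H_{k-1}(S;\Z_2)\qquad(k\geq1).
$$
So the $\mu_j$'s are a basis of $H_1(X;\Z_2)$ and the $T_l$'s are a basis of $H_2(X;\Z_2)$.

\medskip\noindent\emph{Step 1: the pro-$2$ completion $\hat\pi$ of $\pi$.}
The natural map $\mathcal F\to\hat\pi$ is onto. Choose a lift $\tilde c_l\in\mathcal F$ of each $c_l$. We claim that the kernel $\mathcal K$ is the closed normal subgroup $\mathcal K_0$ generated by the $b$ relators $\tilde c_l\mu_{j(l)}\tilde c_l^{-1}\mu_{j(l)}^{\pm1}$.

If not, since $\mathcal F$ is pro-$2$, it has a closed normal subgroup $\mathcal K_1\supset\mathcal K_0$ of index $2$ in $\mathcal K$. Then $\mathcal F/\mathcal K_1$ is a central extension of $\hat\pi$ by $\Z_2$. Its class pulls back to a class of $H^2(X;\Z_2)$ that vanishes on each $T_l$, because $\pi_1(T_l)\to\hat\pi$ lifts to $\mathcal F/\mathcal K_1$. So this class is zero. As $H^2(\pi;\Z_2)$ injects in $H^2(X;\Z_2)$, the map $\pi\to\hat\pi$ lifts to $\mathcal F/\mathcal K_1$, and the lift extends to $\hat\pi$. Therefore $\mathcal F/\mathcal K_1\cong\hat\pi\times\Z_2$. This group cannot be generated by $m$ elements, a contradiction.

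\medskip\noindent\emph{Step 2: the representation.}
We use Lemma~\ref{lem:2-adic}. Let $I\subset C_0$ be the ideal generated by the $2b$ odd elements obtained by equating the coordinates of $\tilde c_lu_{j(l)}$ and $u_{j(l)}$. In $GL_3(C_0/I)$ the image of $\tilde c_l$ commutes with the involution $\rf_{u_{j(l)}}$, so the relators vanish. By Step 1 we get a homomorphism
$$
\rho:\pi\to GL_3(C),\qquad C:=(C_0/I)\otimes\K,
$$
that sends every meridian to a reflection. The algebra $C$ has deficiency $m-b=\chi(S)$, and it is generated by the coordinates of the labels of the $\mu_j$'s.

Modulo the maximal ideal of $C$, which is nilpotent, the group $\Gamma:=\rho(\pi)$ lies in $\{1,{\rm diag}(1,-1,-1)\}$. Hence $\Gamma$ is solvable.

\medskip\noindent\emph{Step 3: a smooth surface.}
Let $\mathcal T$ be the union of $\nu S$ and the mapping cylinder of $Y\subset X\to K(\Gamma,1)$, glued along $Y$. There is a map $f:Z\to\mathcal T$ that is the identity on $\nu S$ and has $f^{-1}(S)=S$. The group $\pi_1(\mathcal T)$ is the quotient of $\Gamma$ by the normal closure of the $\rho(\mu_j)$'s. So it is a solvable quotient of the perfect group $\pi_1(Z)$, and it is trivial. Since $Z$ is acyclic, obstruction theory shows that $f$ is null-homotopic.

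Thus $f|_{S^3}$ extends to a map $D^4\to\mathcal T$. We make it transverse to the zero section $S\subset\nu S$ without changing it on $S^3$. The preimage of $S$ is a smooth surface $F$ with $\partial F=L$, possibly with closed components. The map $D^4\setminus F\to\mathcal T\setminus S\simeq K(\Gamma,1)$ sends each meridian to a conjugate of some $\rho(\mu_j)$, so it defines a labeling. It is full because it takes the value $\rho(\mu_j)$ on $\mu_j$.

\medskip\noindent\emph{Step 4: the closed components.}
The group $\Gamma$ is finitely generated, and it is normally generated by the $\rho(\mu_j)$'s. So it is generated by finitely many of their conjugates. For each of these we add to $F$ a small unknotted sphere, and we send its meridian to that conjugate. Now $\pi_1(D^4\setminus F)\to\Gamma$ is onto.

Therefore any closed component can be joined to a component with boundary by an arc along which their two meridians have the same label. Attach a tube along the arc. On the group of the complement this only identifies one of the two meridians with the other or its inverse \cite{Bo}. So the labeling survives, and it is still full and onto $\Gamma$. We repeat until no closed component is left.
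\end{proof}

\section{The algebraic part of the proof}

\subsection{The result}

\begin{theo}\label{theorem:quantum}
If a smooth surface $F\subset D^4$ has a full $C$-labeling and $C$ has deficiency $d$, then $\ord_i\langle\partial F\rangle\geq d$.
\end{theo}

To prove it we show that labelings appear naturally when the Temperley-Lieb representation of the braid group $B_N$ is expanded at $q=i$.

\subsection{A Clifford algebra}

Let $R$ be the localization of $\K[A]$ at $A=\zeta$. It is a discrete valuation ring with uniformizer $\delta$, and its valuation extends $\ord_i$. Let $h$ be a square root of $\delta$.

Consider the exterior algebra over $R[h]$ on $N$ generators, with its basis indexed by $\{0,1\}^N$. Let $a_j$ and $b_j$ be the exterior product and the contraction with the $j^{\rm th}$ generator, and let $n_j:=a_jb_j$. The operator
$$
e_j:=(a_j-q^{-1}a_{j+1})(b_{j+1}-qb_j)-\delta\, n_jn_{j+1}
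$$
acts only on the positions $j,j+1$. It kills $00$ and $11$, and on the span of $10$ and $01$ it has matrix $\left(\begin{smallmatrix}-q&1\\1&-q^{-1}\end{smallmatrix}\right)$. This is the usual tensor representation of the Temperley-Lieb algebra. The group $B_N$ acts by $\sigma_j^{\pm1}=A^{\pm1}+A^{\mp1}e_j$.

Let $\cA$ be the $R$-algebra generated by the odd operators $x_j:=ha_j$ and $y_j:=hb_j$. They anticommute, except that $x_jy_j+y_jx_j=\delta$. So the ordered monomials without repeated letters form a basis of $\cA$, and
$$
\Lambda:=\cA/\delta\cA\cong\Lambda_{2N}.
$$
The supercommutator $[f,f']$ of two elements of $\cA$ lies in $\delta\cA$. The class of $\delta^{-1}[f,f']$ defines a bracket $\{f,f'\}$ on $\Lambda$. We denote the supertrace by $\str$.

\begin{lem}\label{lem:trace}
We have $\str(\cA)\subset\delta^NR$. There is $\kappa\in\cA$ such that the closure $\hat\beta$ of any $\beta\in B_N$ has $\langle\hat\beta\rangle=\str(\beta\kappa)$.
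\begin{proof}
The only ordered monomial with non zero supertrace is $\prod_jx_jy_j$, and its supertrace is $(-\delta)^N$. The bracket of $\hat\beta$ is the Markov trace ${\rm tr}(\beta\prod_j\kappa_j)$, where $\kappa_j$ is $-q^{-1}$ if $n_j=0$ and $-q$ if $n_j=1$. Since $\kappa_j=-q^{-1}(-1)^{n_j}(1+qx_jy_j)$, we can take $\kappa=(-q^{-1})^N\prod_j(1+qx_jy_j)$.
\end{proof}
\end{lem}

\subsection{The action of the braid group}

\begin{lem}\label{lem:action}
Conjugation by $B_N$ preserves $\cA$, so $B_N$ acts on $\Lambda$. There are $u_1,\ldots,u_N\in\cS(\Lambda)$ whose coordinates $\xi_j,\eta_j$ freely generate $\Lambda$ and such that
\begin{equation}\label{eqn:action}
\sigma_j(u_j)=u_{j+1},\qquad\sigma_j(u_{j+1})=\rf_{u_{j+1}}u_j,\qquad\sigma_j(u_k)=u_k\quad(k\neq j,j+1).
\end{equation}
Moreover $\delta e_1\in\cA$, and its class in $\Lambda$ is
\begin{equation}\label{eqn:H}
H=1-u_1\cdot u_2=(1-\xi_1\eta_1)(\xi_1-\xi_2)(\eta_1-\eta_2).
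\end{equation}
\begin{proof}
Clearly $\delta e_j\in\cA$, hence $[e_j,\cA]\subset\cA$. The generators with index different from $j,j+1$ commute with $e_j$. If $z$ is one of the other four, then $e_jze_j=0$ because $z$ changes $n_j+n_{j+1}$. Therefore
\begin{equation}\label{eqn:conj}
\sigma_j^{\pm1}z\sigma_j^{\mp1}=z+q^{\mp1}[e_j,z]-z\,\delta e_j\in\cA .
\end{equation}

From now on we work in $\Lambda$, where $q=i$. Set $\xi_1:=x_1$, $\eta_1:=iy_1$ and $u_{j+1}:=\sigma_j(u_j)$. With $P=x_1+ix_2$, $Q=y_2-iy_1$ and $\Omega=x_1y_1x_2y_2$ we have
$$
H=PQ-\Omega,\qquad\{H,x_1\}=-iP-x_1x_2y_2,\qquad\{H,y_1\}=-Q+y_1x_2y_2 .
$$
For $z=\xi_1,\eta_1$ the equation (\ref{eqn:conj}) reads
\begin{equation}\label{eqn:conj2}
\sigma_1^{\pm1}(z)=(1-H)z\mp i\{H,z\},
\end{equation}
and it gives
$$
\xi_2=-ix_2+x_1y_1x_2,\qquad\eta_2=2iy_1-y_2+(ix_1-2x_2)y_1y_2 .
$$
Hence $(\xi_1-\xi_2)(\eta_1-\eta_2)=PQ-2\Omega$ and $\xi_1\eta_1\xi_2\eta_2=-\Omega$. By definition
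$$
1-u_1\cdot u_2=(\xi_1-\xi_2)(\eta_1-\eta_2)-\xi_1\eta_1\xi_2\eta_2,
$$
and (\ref{eqn:H}) follows.

The same computation shows that the linear parts of $\sigma_j(x_j)$ and $\sigma_j(y_j)$ are $-ix_{j+1}$ and $2y_j+iy_{j+1}$. So the linear parts of the $\xi_j,\eta_j$ are related to the $x_j,y_j$ by an invertible triangular matrix, and they freely generate $\Lambda$.

Adding the two equations (\ref{eqn:conj2}) we get $\sigma_1(z)+\sigma_1^{-1}(z)=2(u_1\cdot u_2)z$. Now apply $\sigma_1$, which fixes $H$. We find that $\sigma_1(u_2)$ and $\rf_{u_2}u_1$ have the same coordinates, so they are equal.

The third formula of (\ref{eqn:action}) follows from the braid relations, since $u_k=\sigma_{k-1}\cdots\sigma_1(u_1)$ and $\sigma_j$ fixes $u_1$ for $j\geq2$. Finally, the braid $w=(\sigma_{j-1}\cdots\sigma_1)(\sigma_j\cdots\sigma_2)$ sends $(u_1,u_2)$ to $(u_j,u_{j+1})$ and $w\sigma_1w^{-1}=\sigma_j$. This gives the second formula for every $j$.
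\end{proof}
\end{lem}

Let $\mu_1,\ldots,\mu_N$ be standard meridians of the disk with $N$ punctures. We choose them so that the Artin action is $\sigma_j(\mu_j)=\mu_{j+1}$ and $\sigma_j(\mu_{j+1})=\mu_{j+1}^{-1}\mu_j\mu_{j+1}$. By (\ref{eqn:action}) the homomorphism $\mu_j\mapsto\rf_{u_j}$ is $B_N$-equivariant. So if we give the $\mu_j$'s labels in $\cS(C)$, and $\psi:\Lambda\to C$ sends $u_j$ to the label of $\mu_j$, then for every $w\in B_N$
\begin{equation}\label{eqn:labels}
\text{the label of }w(\mu_j)\text{ is }\psi(w(u_j)).
\end{equation}

\subsection{Proof of Theorem~\ref{theorem:quantum}}

\begin{lem}\label{lem:kernel}
If $C$ has deficiency $d$, the kernel of any epimorphism $\psi:\Lambda\to C$ is generated by $2(N-d)$ odd elements.
\begin{proof}
In a presentation of $C$, a relation with non zero linear part can be taken as a generator and then removed. So we may suppose that $C$ is the quotient of some $\Lambda_e$ by $e-2d$ odd elements without linear part. Lift $\psi$ to $\Lambda\to\Lambda_e$. The lift is onto on the linear parts. After a change of generators it is the projection that kills $2N-e$ of them. These generators and the lifts of the $e-2d$ relations generate $\ker\psi$.
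\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{theorem:quantum}]
\emph{Step 1: $F$ is ribbon and orientable.}
By Rudolph \cite[Sections 3 and 4]{Ru}, $F$ is isotopic to a braided surface. This means that for some $N$ and some $w_l\in B_N$
$$
\partial F=\hat\beta,\qquad\beta=\prod_lw_l\sigma_1^{\pm1}w_l^{-1},\qquad
\pi_1(D^4\setminus F)=\big\langle\mu_1,\ldots,\mu_N\ \big|\ w_l(\mu_1)=w_l(\mu_2)\big\rangle .
$$
The labels of the $\mu_j$'s define $\psi:\Lambda\to C$, which is onto because the labeling is full. Let $I$ be its kernel. By (\ref{eqn:labels}) we have $\psi(w_l(u_1))=\psi(w_l(u_2))$. Hence (\ref{eqn:H}) gives $w_l(H)\in I^2$.

By Lemma~\ref{lem:kernel} there are odd elements $s_1,\ldots,s_p\in\cA$, with $p=2(N-d)$, whose classes generate $I$. Set $\cA':=\cA+h\cA$ and $s'_a:=s_a/h$, and let $\mathcal N$ be the algebra generated by $\cA'$ and the $s'_a$'s. We have
$$
[s'_a,\cA']\subset\cA',\qquad s'_as'_b+s'_bs'_a\in\cA',\qquad (s'_a)^2\in\cA' .
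$$
So $\mathcal N$ is spanned by the products $s'_{a_1}\cdots s'_{a_k}f$ with $a_1<\ldots<a_k$ and $f\in\cA'$. In particular $\mathcal N\subset h^{-p}\cA'$.

Since $w_l(H)\in I^2$, we can write $\delta\,w_le_1w_l^{-1}=\sum s_as_bf_{ab}+\delta f$ with $f_{ab},f\in\cA$. Thus $w_le_1w_l^{-1}\in\mathcal N$ for every $l$, and therefore $\beta\in\mathcal N$. By Lemma~\ref{lem:trace}
$$
\langle\partial F\rangle=\str(\beta\kappa)\in h^{2N-p}R[h]=\delta^dR[h].
$$

\medskip\noindent\emph{Step 2: $F$ is ribbon.}
Describe $F$ by disks and bands, and orient the disks. The group of $F$ has one generator for each disk, and each band gives a relation that equates two meridians. Suppose that a band is not compatible with the orientations. Adding a half-twist to it creates a crossing, whose two smoothings give the original band and no band. By the skein relation, $\langle\partial F\rangle$ is a $\Z[A^{\pm1}]$-combination of the brackets obtained by twisting the band and by deleting it.

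Deleting the band removes a relation. Twisting it changes a relation $\mu=\mu'$ into $\mu=\mu'^{-1}$. As reflections are involutions, in both cases the labels of the disks still define a full $C$-labeling. We do this for all such bands and apply Step 1.

\medskip\noindent\emph{Step 3: the general case.}
The ribbon surface $F'$ of Lemma~\ref{lem:Morse} inherits a full $C$-labeling. An expansion $L''$ of $\partial F'$ bounds a ribbon surface obtained by adding $p$ disks and $p$ bands to $F'$. Label the new disks with $2p$ new free odd generators. For each new band, impose that the labels of its two meridians have the same coordinates. We get a full labeling in a quotient of $C\otimes\Lambda_{2p}$ by $2p$ odd elements, and this algebra has deficiency $d$. By Step 2, $\ord_i\langle L''\rangle\geq d$. We conclude by Lemma~\ref{lem:fusion}.
\end{proof}

\section{Links with vanishing Milnor invariants}

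In this section we prove Theorem~\ref{theorem:Milnor} and Proposition~\ref{prop:Bing}.

\subsection{The divisibility}\label{subsec:div}

\begin{proof}[Proof of Theorem~\ref{theorem:Milnor}-(1.)]
Every $n$-component link has $\ord_i\langle L\rangle\leq n$ \cite[Lemma 1]{Ei}, so we need only the other inequality.

By \cite{Mi}, a choice of $n$ meridians identifies the lower central quotients of the free group of rank $n$ with those of $\pi_1(S^3\setminus L)$. So the pro-$2$ completions are also identified, and Lemma~\ref{lem:2-adic} gives a full $\Lambda_{2n}$-labeling of $L$. Write $L=\hat\beta$ with $\beta\in B_N$. The group of $L$ is $\langle\mu_1,\ldots,\mu_N\mid\beta(\mu_j)=\mu_j\rangle$. By (\ref{eqn:labels}) we get an epimorphism $\psi:\Lambda\to\Lambda_{2n}$ with $\psi\circ\beta=\psi$.

\medskip\noindent\emph{Step 1: the linear part.}
Let $\fm$ be the maximal ideal of $\Lambda$, and identify $\fm/\fm^2$ with the span $E$ of the $x_j,y_j$. The bracket restricts to a non degenerate symmetric form on $E$, and for $z\in E$ the operator $\{z,\cdot\}$ is the contraction with $z$. The braid induces an isometry $\beta_1$ of $E$. Hence $E_0:=\ker(\beta_1-1)$ is dual to $E':=E/{\rm im}(\beta_1-1)$.

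By (\ref{eqn:action}), in the basis $\xi_j,\eta_j$ the map $\beta_1$ has an integer matrix. Modulo $2$ it is a permutation matrix with $2n$ cycles, so $\dim E'\leq2n$. The existence of $\psi$ shows that $\dim E'=2n$.

Choose $z_1,\ldots,z_{2N-2n}\in E$ such that the elements $g_a:=\beta(z_a)-z_a$ have independent linear parts. They lie in $\ker\psi$, and they generate an ideal of codimension $2^{2n}$. So they generate $\ker\psi$. For $z\in E_0$ we can therefore write in $\cA$
\begin{equation}\label{eqn:syzygy}
\beta(z)-z=\sum_ac_a\big(\beta(z_a)-z_a\big)+\delta b,
\end{equation}
with $c_a$ even and $b$ odd. Comparing linear parts, we see that the class of each $c_a$ lies in $\fm^2$.

\medskip\noindent\emph{Step 2: a twisted trace.}
Define $\tau:\cA\to R$ by $\tau(f):=\str(\beta f)$. It vanishes on the odd elements. For odd $z$ and $f$, the cyclicity of the supertrace gives
\begin{equation}\label{eqn:cyclic}
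\tau\big(f(\beta(z)-z)\big)=-\tau([z,f]).
\end{equation}
Let $m$ be the minimal order of an element of $\tau(\cA)$, and let $\bar\tau:\Lambda\to\K$ be the reduction of $\delta^{-m}\tau$. It is non zero, and by (\ref{eqn:cyclic}) it vanishes on $\ker\psi$. Multiply (\ref{eqn:syzygy}) on the left by an odd $f$, apply $\tau$, use (\ref{eqn:cyclic}) and divide by $\delta^{m+1}$. We get
\begin{equation}\label{eqn:derivative}
\bar\tau(\{z,f\})=\sum_a\bar\tau(\{z_a,fc_a\})-\bar\tau(fb)\qquad(z\in E_0).
\end{equation}

Let $k$ be the largest integer with $\bar\tau(\fm^k)\neq0$. It is even. Since $\bar\tau$ kills $\fm^{k+1}$ and the ideal of the $g_a$'s, it induces a non zero linear form on $\bigwedge^kE'$. If $f$ has degree $k+1$, all the arguments on the right of (\ref{eqn:derivative}) lie in $\fm^{k+1}$. So this linear form vanishes on all the contractions of elements of $\bigwedge^{k+1}E'$. If $k<2n$ these contractions span $\bigwedge^kE'$, which is impossible. Hence $k\geq2n$.

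Some monomial $f$ of degree $k$ in the $x_j,y_j$ has $\ord_i\tau(f)=m$. But $f$ is $h^k$ times an integer matrix, and $\beta$ has entries in $R$. So $m\geq k/2\geq n$. Finally $\langle L\rangle=\tau(\kappa)$ by Lemma~\ref{lem:trace}.
\end{proof}

\subsection{The congruence}

Let $a_k(L)$ be the coefficient of $z^k$ in the Conway polynomial.

\begin{lem}\label{lem:two}
If $L=K_1\cup K_2$ has linking number $0$, then
$$
\widetilde V(L)-V(K_1)V(K_2)\equiv\tfrac32\,a_3(L)(t-1)^3\mod(t-1)^4 .
$$
\begin{proof}
We use the double crossing changes of \cite[Section 4]{LW}. Both sides vanish on split links. We can split $L$ by switching pairs of crossings of opposite signs between $K_1$ and $K_2$. For one such pair, (\ref{eqn:skein}) and the Conway relation give
\begin{align*}
\widetilde V(L_{+-})-\widetilde V(L_{-+})&=-t\,\frac{t-1}{t+1}\big(V(L_{0-})-V(L_{-0})\big),\\
a_3(L_{+-})-a_3(L_{-+})&=a_2(L_{0-})-a_2(L_{-0}).
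\end{align*}
Here $L_{0-}$ and $L_{-0}$ are knots, and a knot has $V(K)\equiv1-3a_2(K)(t-1)^2$ modulo $(t-1)^3$. So the two sides change in the same way.
\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{theorem:Milnor}-(2.)]
Set $\widetilde V(\varnothing)=1$ and define $\Phi$ by $\widetilde V(L)=\sum_{L'\subset L}\Phi(L')$, where $L'$ runs over all sub-links. If $L'$ has $k\geq1$ components and its linking numbers vanish, then $\Phi(L')$ vanishes at least $k+1$ times at $t=1$ (Ohtsuki \cite{Oh}, see \cite[Lemma 4.2]{LW}).

For a 2-component sub-link, $a_3(L')$ is the Milnor invariant $\bar\mu(1122)$ up to sign \cite{Co}, so it is zero. Lemma~\ref{lem:two} then gives $\Phi(L')\equiv0$ modulo $(t-1)^4$. Therefore
$$
\widetilde V(L)\equiv1+\sum_j(V(K_j)-1)\equiv\prod_jV(K_j)\mod(t-1)^4 .
$$
By the first point, $D:=\widetilde V(L)-\prod_jV(K_j)$ lies in $\Z[t^{\pm1}]$. So it lies in $(t-1)^4\Z[t^{\pm1}]$, and $D(i)\in4\Z[i]$.

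On the other hand, for a link with zero linking numbers the value of $\widetilde V$ at $t=i$ is $\pm1$, according to the Arf invariant \cite[Chapter 10]{Li}. Thus $D(i)\in\{0,\pm2\}$, so $D(i)=0$ and $t^2+1$ divides $D$. At $t=-1$ we have $(t-1)^4(t^2+1)=32$.
\end{proof}

\subsection{The Alexander module is not enough}

\begin{proof}[Proof of Proposition~\ref{prop:Bing}]
Let $B$ be the Borromean rings. The exterior of $L$ is the union of the exterior $E(B)$ of $B$ and three copies of the exterior of the Bing pattern. The meridians of $B$ are null-homologous in these copies. So the coefficient system $\Q(t_1,\ldots,t_6)$ is trivial on $E(B)$, and in the Mayer-Vietoris sequence $B$ appears only through the map $H_*(\partial E(B);\Q)\to H_*(E(B);\Q)$. Since the linking numbers vanish, this map is the same as for $O^3$. The Bing double of $O^3$ is $O^6$, so the Alexander module of $L$ has rank $5$.

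Give all the components the 0-framing, and let $z$ be the core of the solid torus. The Bing pattern meets a meridian disk twice, and it has bracket $\delta^2$ in an unknotted solid torus. So its skein is $\delta^2+\gamma(z^2-\delta^2)$ for some $\gamma\in\Z[A^{\pm1}]$. Doubling one component of the Hopf link gives $B$, hence
$$
\langle B\rangle=\delta^3+\gamma\,\delta\big((q^2+q^{-2})^2-\delta^2\big).
$$
As $B$ has non zero determinant, $\ord_i\gamma=0$. The proper sub-links of $B$ are trivial, so $\langle L\rangle=\delta^6+\gamma^3J$, where $J$ is the bracket of $B$ with all components colored by $z^2-\delta^2$.

Set $\{k\}=q^k-q^{-k}$ and $P_k=\prod_{j=0}^{k-1}(-z-q^{2j+1}-q^{-2j-1})$. By Habiro \cite[Section 14]{Ha}, the bracket of $B$ colored by $P_j,P_k,P_l$ is zero unless $j=k=l$, and in that case it is
$$
(-1)^k\big(\{1\}\cdots\{k\}\big)^3\,\frac{\{k+1\}\cdots\{2k+1\}}{\{1\}} .
$$
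We have $z^2-\delta^2=P_2+\frac{\{4\}}{\{1\}}P_1$, hence
$$
J=\frac{\{2\}^3\{3\}\{4\}}{\{1\}}\Big(\{1\}^3\{5\}-(q^2+q^{-2})^2\Big).
$$
The fraction has order $4$ and the last factor is $12$ at $q=i$. Therefore $\ord_i\langle L\rangle=4$.
\end{proof}

\section{Open questions}

We have not settled the following two questions. For the first one, the integral hypothesis on $Z$ is needed only in Steps 3 and 4 of the proof of Theorem~\ref{theorem:topol}. If $S$ is a union of disks, Theorem~\ref{theorem:Milnor} applies whenever the Milnor invariants of $\partial S$ vanish.

\begin{quest}
Does Theorem~\ref{theorem:main} hold for surfaces in $\Z_2$-homology balls?
\end{quest}

By Theorem~\ref{theorem:Milnor}, the order is constant on the concordance class of every link with vanishing Milnor invariants.

\begin{quest}
Is $\ord_i\langle L\rangle$ a concordance invariant of all links in $S^3$?
\end{quest}

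\end{document}
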